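\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}\newcommand{\W}{\mathbb W}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Gr}{Gr}

\title[The third Betti number of hyperk\"ahler varieties]{The third Betti number of hyperk\"ahler varieties and generalized Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact hyperk\"ahler manifold or orbifold, of any dimension, with $b_2\geq 6$. We prove that $b_3\leq 8$, and that $b_3=0$ if $b_2\geq 8$. Generalized Kummer varieties, with $(b_2,b_3)=(7,8)$, show that both bounds are sharp. The proof computes the obstruction to deforming the tangent bundle along a class in $H^{2,1}$, and uses no Lagrangian fibration. We then consider manifolds of dimension at least six with $b_2\geq7$ and $b_3\neq0$. Under a condition on the fibers of a Lagrangian fibration in codimension at most two, we reconstruct an abelian surface and show that $X$ is of generalized Kummer type.
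\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generalized Kummer varieties}
Four kinds of compact hyperk\"ahler manifolds are known: the deformations of Hilbert schemes of K3 surfaces, the deformations of the generalized Kummer varieties $\mathrm{Kum}^n(A)$, and O'Grady's two examples. Only the generalized Kummer varieties have cohomology in degree three. For them $b_2=7$ and $b_3=8$. The group $H^3$ starts out as $H^1(A)\oplus H^3(A)$, and it survives in every deformation, although the abelian surface $A$ does not.

Explicit degenerations of these varieties were recently built from degenerations of $A$ by Halle, Hulek and Zhang \cite{HHZ}; see also \cite{KH}. One would like to know how much of hyperk\"ahler geometry is reached by such constructions. Can $H^3$ be larger than it is for $\mathrm{Kum}^n(A)$? Does a nonzero $H^3$ always come from an abelian surface?

\subsection{Previous work}
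For fourfolds, Guan \cite{Guan} showed that $b_3=0$ if $b_2\geq 8$, that $b_3\leq 8$ if $b_2=7$, and that $b_3\leq16$ if $b_2=6$. In every dimension $H^3$ is a sum of spin representations, so a nonzero $b_3$ is exponentially large in $b_2$ \cite{Voisin}. Kim and Laza \cite{KL} showed that a conjecture of Green, Kim, Laza and Robles \cite{GKLR} would force $b_2\leq7$ whenever $b_3\neq0$. For sixfolds, the vanishing of $b_3$ was proved for $b_2\geq19$ in \cite{FWWZ}.

The SYZ conjecture is now a theorem \cite{EM,OAI}, and the base of a Lagrangian fibration is a projective space \cite{OAI,Liu}. By restricting a fibration to lines, Fu, Wang and Zheng \cite{FWZ} proved that $b_2\leq23$ in dimension at least $20$. Engel and Marquand \cite{EMa} report on a proposed classification of manifolds with $b_2\geq5$ by the Radon transform, and sketch the argument in dimension at least $12$. Once complete, such a classification would imply Theorems \ref{thm:A} and \ref{thm:C} for manifolds of the dimensions it covers. It does not address orbifolds, of which there are many more deformation types.

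\subsection{Main results}
By a \emph{hyperk\"ahler orbifold} of dimension $2n$ we mean a compact complex orbifold with a K\"ahler metric of holonomy $\mathrm{Sp}(n)$. This includes irreducible holomorphic symplectic manifolds and the irreducible symplectic orbifolds of \cite{Menet}.

\begin{theorem}\label{thm:A}
Let $X$ be a hyperk\"ahler orbifold with $b_2\geq6$ and $b_3\neq0$. Then
\[(b_2,b_3)\in\{(6,4),\ (6,8),\ (7,8)\}.\]
In particular, $b_3=0$ whenever $b_2\geq8$.
\end{theorem}

This proves the Kim--Laza bound in degree three unconditionally, and bounds $b_3$ independently of the dimension.

\subsubsection{The tangent bundle}
A class $u\in H^{2,1}=H^1(\Omega^2_X)\subset H^1(\End T_X)$ is a first order deformation of $T_X$. We compute the norm of its obstruction $u\circ u$ inside the cohomology ring. A priori the answer involves unknown parts of $H^4$, but we find that these contributions are determined by a universal identity. The norm of $u\circ u$ then equals that of its projection onto a product of two classes in $H^1(T_X)$. Hence $u\circ u$ is such a product (Theorem \ref{thm:B}), and this leaves no room for a larger $H^3$.

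In particular the tangent bundle of every generalized Kummer variety of dimension at least four is obstructed, which Bottini \cite{Bottini} proved for fourfolds. Our use of contractions with the symplectic form is in the spirit of Rozansky--Witten theory \cite{HS}.

\subsubsection{The extremal case}
For a Lagrangian fibration $\pi\colon X\to\PP^n$, the group $H^3(X,\Q)$ always restricts to zero on the smooth fibers. Consider the following condition.
\begin{itemize}
\item[(H)] The restriction $H^3(X,\Q)\to H^3(X_b,\Q)$ is zero for all $b$ outside an analytic subset of codimension at least three.
\end{itemize}
It holds if $X$ is projective and the fibers outside codimension three are integral (Remark \ref{rem:H}).

\begin{theorem}\label{thm:C}
Let $X$ be a hyperk\"ahler manifold of dimension $2n\geq6$ with $b_2\geq7$ and $b_3\neq0$. If some deformation of $X$ has a Lagrangian fibration satisfying \textup{(H)}, then $X$ is deformation equivalent to $\mathrm{Kum}^n(A)$.
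\end{theorem}

The proof starts from a local system with finite monodromy on the space of lines. This local system and the use of the Radon transform appear in \cite{FWZ,EMa}. The new step is to turn $H^3$ into a Higgs field on it and to diagonalize this field. No classification of reflection groups is needed, so the dimensions $6$, $8$ and $10$ require no special treatment.

\subsection{Open questions}
We have not been able to remove (H) from Theorem \ref{thm:C}. Our method gives no bound on $b_3$ when $b_2\leq5$, and it does not decide whether the two cases with $b_2=6$ occur.

\subsection{Structure of the paper}
Section \ref{sec:prel} fixes notation. Section \ref{sec:quartic} proves the basic identity, and Section \ref{sec:tangent} deduces Theorem \ref{thm:A}. The remaining sections prove Theorem \ref{thm:C}. We construct the Higgs field in Section \ref{sec:lines}, diagonalize it in Section \ref{sec:diag}, and recover the abelian surface in Section \ref{sec:surface}.

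\subsection{Conventions}
Cohomology has complex coefficients unless others are indicated, and Tate twists are suppressed. We assume $n\geq2$, since $b_3=0$ for $n=1$, and we put $m=n(n-1)$.

\section{Preliminaries}\label{sec:prel}

\subsection{The Looijenga--Lunts--Verbitsky algebra}
Let $X$ be a hyperk\"ahler orbifold with symplectic form $\sigma$ and Beauville--Bogomolov form $(\,,)$, scaled so that $(\sigma,\bar\sigma)=1$. Every holomorphic form is a polynomial in $\sigma$.

\subsubsection{}
Let $L_\beta$ be the product with $\beta\in H^2$. By \cite{LL,Ver96}, the Lie algebra $\mathfrak{so}(H^2(X,\R))$ acts on $H^*(X,\R)$ by derivations. Moreover, there are commuting operators $\Lambda_\alpha$ of degree $-2$, linear and equivariant in $\alpha\in H^2$, such that
\begin{equation}\label{eq:llv}
[\Lambda_\alpha,L_\beta]=(n-\tfrac k2)(\alpha,\beta)+\alpha\wedge\beta\quad\text{on }H^k.
\end{equation}
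Here $\alpha\wedge\beta\in\mathfrak{so}(H^2)$ sends $\gamma$ to $(\beta,\gamma)\alpha-(\alpha,\gamma)\beta$. The element $\sigma\wedge\bar\sigma$ acts on $H^{p,q}$ by $(p-q)/2$. The operator $\Lambda_{\bar\sigma}$ is the contraction with the bivector $\sigma^{-1}$, and $\Lambda_\sigma$ is its conjugate.

The proof in \cite[\S4]{LL} uses Hodge theory and the fact that hyperk\"ahler triples span an open set of $3$-planes in $H^2(X,\R)$. For orbifolds this fact follows from the Calabi--Yau and local Torelli theorems, so the proof applies unchanged. We refer to \cite{Fujiki,Menet} for these theorems and for the Fujiki relation.

\subsubsection{}
A \emph{hyperbolic pair} consists of isotropic classes $e,f\in H^2$ with $(e,f)=1$. Given one, put
\[\Lambda=\Lambda_f,\qquad \Lambda'=\Lambda_e,\qquad E(x)=\frac{\int_X x\exp(e+f)}{\int_X\exp(e+f)}.\]
The Fujiki relation reads
\begin{equation}\label{eq:fujiki}
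E(\exp\beta)=\bigl(\tfrac12(e+f+\beta,\,e+f+\beta)\bigr)^n .
\end{equation}
For $(e,f)=(\sigma,\bar\sigma)$ the functional $E$ is the complete contraction. It equals $\Lambda^a\Lambda'^b/a!\,b!$ on $H^{2a,2b}$.

\subsection{Spinors}\label{ss:spin}
Assume $b_2\geq6$, and let $N\subset H^2(X,\R)$ have signature $(3,3)$. Then $\mathfrak{so}(N)\cong\mathfrak{sl}_4(\R)$. Since $H^{3,0}=0$, and all hyperbolic pairs are conjugate, every $e\wedge f$ has eigenvalues $\pm\frac12$ on $H^3$. So $H^3$ is a sum of spin representations. As an $\mathfrak{sl}_4(\R)$-module, $H^3(X,\R)$ is a sum of copies of $\R^4$ and of its dual.

\subsubsection{}
Let $S\subset H^3(X,\R)$ be an irreducible submodule. Choose an equivariant isomorphism $\bigwedge^2S_\C\cong N_\C$, which is unique up to a scalar. The cup product becomes an equivariant map
\[y\colon N_\C\to H^6.\]
For a hyperbolic pair $(e,f)$ in $N_\C$ there is a basis $u_0,\dots,u_3$ of $S_\C$ with $e=u_0\wedge u_1$ and $f=u_2\wedge u_3$. We call it \emph{adapted}. Then
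\[e_2=u_0\wedge u_2,\quad f_2=u_3\wedge u_1,\qquad e_3=u_0\wedge u_3,\quad f_3=u_1\wedge u_2\]
are two further hyperbolic pairs, and the three pairs are mutually orthogonal.

Since $H^1=0$, formula \eqref{eq:llv} gives $\Lambda(\tau u)=(f\wedge\tau)u$ for $u\in H^3$ and $\tau\perp e,f$. The operator $f\wedge\tau$ sends $e$ to $-\tau$. For $\tau\in N_\C$ it maps $\langle u_0,u_1\rangle$ to $\langle u_2,u_3\rangle$. It follows that
\begin{equation}\label{eq:cliff}
\Lambda(e_2u_0)=\Lambda(e_3u_0)=0,\qquad
\Lambda(f_2u_0)\Lambda(f_3u_0)=\Lambda(e_2u_1)\Lambda(e_3u_1)=y(f).
\end{equation}

\subsubsection{}
Let $M\subset H^*$ be the subring generated by $N$. Under the operators $L_\alpha,\Lambda_\alpha$ with $\alpha\in N$ it is an irreducible module, and it has multiplicity one because it contains $H^0$. Its invariant complement $M'$ is orthogonal to it for the Poincar\'e pairing, so $E(MM')=0$.

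Let $Q=ef+e_2f_2+e_3f_3\in H^4$. By equivariance
\[y(\beta)=c\,Q\beta+y_0(\beta),\qquad y_0(\beta)\in M',\]
for a constant $c$. For $\alpha\in N$ of nonzero square, the pairing $\int uv\alpha^{2n-3}$ sees only the first term. If $\alpha$ is a K\"ahler class and $\sigma\in N_\C$, this pairing is nonzero on $S$ by the Hodge--Riemann relations. All choices of $N$ are conjugate under the real spin group. Hence
\[k:=(n+2)c\neq0 .\]

\section{A quartic identity}\label{sec:quartic}

We keep the notation of \S\ref{ss:spin}.

\begin{prop}\label{prop:key}
Let $a=\Lambda(u_0u_1)\in H^4$. Then
\[E\bigl((\Lambda a)^2\bigr)-E(a^2)=2mk^2\qquad\text{and}\qquad E(y(f))=mk.\]
\end{prop}

The spin group acts by ring automorphisms. We may therefore assume throughout this section that $(e,f)=(\sigma,\bar\sigma)$. Then $u_0,u_1\in H^{2,1}$ and $u_2,u_3\in H^{1,2}$. Put $a'=\Lambda'y(f)$ and
\[D=E(aa')-\sum_{i=2,3}E\bigl(\Lambda y(e_i)\cdot\Lambda y(f_i)\bigr).\]
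We evaluate $D$ in two ways.

\subsection{Contractions}

\begin{lemma}\label{lem:wick}
We have $D=E\bigl(\Lambda a\cdot y(f)\bigr)+\frac12E\bigl(a\cdot\Lambda'a'\bigr)$.
\end{lemma}

\begin{proof}
The complete contraction of a product of forms is the sum over all pairings of their holomorphic indices, and likewise of their antiholomorphic indices.

Let $x$ and $z$ have holomorphic degrees $2$ and $4$. A pairing which joins the two indices of $x$ to each other occurs once in $E(xz)$ and twice in $E(x\Lambda z)$. Every other pairing occurs once in both. Thus
\begin{equation}\label{eq:w1}
E(xz)=E(x\cdot\Lambda z)-\tfrac12E(x\cdot\Lambda^2z).
\end{equation}
Apply this to $x=y(f)$ and $z=y(e)$. Then apply its conjugate to $x=a$ and $z=y(f)$. We get
\begin{equation}\label{eq:w2}
E(u_0u_1u_2u_3)=E(aa')-\tfrac12E(a\cdot\Lambda'a')-\tfrac12E(\Lambda a\cdot y(f)).
\end{equation}

Now expand the left side directly. A pairing of the two holomorphic indices of $u_0$, or of $u_1$, contributes nothing, because $\Lambda u_i\in H^{0,1}=0$. In the remaining pairings, either $u_0$ is joined twice to $u_1$, or the four factors form one of the chains $u_2,u_0,u_1,u_3$ and $u_3,u_0,u_1,u_2$. The products $(u_0u_2)(u_3u_1)$ and $(u_0u_3)(u_1u_2)$ are even rearrangements of $u_0u_1u_2u_3$. Therefore
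\[E(u_0u_1u_2u_3)=\tfrac12E(\Lambda a\cdot y(f))+\sum_{i=2,3}E\bigl(\Lambda y(e_i)\cdot\Lambda y(f_i)\bigr).\]
Comparing with \eqref{eq:w2} gives the lemma.
\end{proof}

\subsection{The unknown part of $H^4$}
The next lemma says that $M'$ contributes equally to $D$ and to $E(a^2)$.

\begin{lemma}\label{lem:prim}
We have $\Lambda_\gamma\Lambda_\alpha y_0(\beta)=0$ for all $\alpha,\beta,\gamma\in N_\C$. With $a_0=\Lambda y_0(e)$ and $a_0'=\Lambda'y_0(f)$,
\[E(a_0a_0')-\sum_{i=2,3}E\bigl(\Lambda y_0(e_i)\cdot\Lambda y_0(f_i)\bigr)=E(a_0^2).\]
\end{lemma}

\begin{proof}
The module $M'\cap H^2=N_\C^\perp$ is trivial, and $N^{\otimes3}$ has no invariants. This gives the first claim.

Consider the equivariant map $\alpha\otimes\beta\mapsto\Lambda_\alpha y_0(\beta)\in M'\cap H^4$. It kills the traceless symmetric tensors, because $M'\cap H^{4,0}=0$. So
\[\Lambda_\alpha y_0(\beta)=(\alpha,\beta)s+r(\alpha\wedge\beta),\]
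with $s$ invariant and $r$ equivariant. In particular $a_0=s+r(f\wedge e)$ and $a'_0=s-r(f\wedge e)$.

Let $g\in\mathrm{SO}(N_\C)$ exchange $e$ with $f$ and $e_2$ with $f_2$. It preserves $E$, so $E(s\cdot r(f\wedge e))=0$. Putting $\rho=E(r(f\wedge e)^2)$, we find
\[E(a_0^2)=E(s^2)+\rho,\qquad E(a_0a'_0)=E(s^2)-\rho.\]

The derivation $\xi=(e-f)\wedge e_2$ kills $e+f$, so $E\circ\xi=0$. It sends $f\wedge e$ to $(e+f)\wedge e_2$, and it sends $(e+f)\wedge f_2$ to $2f\wedge e$. Applying $E\circ\xi$ to $r(f\wedge e)\,r((e+f)\wedge f_2)$ gives
\[E\bigl(r((e+f)\wedge e_2)\,r((e+f)\wedge f_2)\bigr)=-2\rho .\]
Expand the left side into four terms. Two of them pair a class of type $(3,1)$ killed by $\Lambda$ with a class of type $(1,3)$, so they vanish. The other two are exchanged by $g$. Hence
\[E\bigl(\Lambda y_0(e_2)\cdot\Lambda y_0(f_2)\bigr)=E\bigl(r(f\wedge e_2)\,r(f\wedge f_2)\bigr)=-\rho.\]
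The same holds for $i=3$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
From \eqref{eq:llv} one obtains
\[\Lambda_\alpha(Q\beta)=(n+2)\alpha\beta+(n-2)(\alpha,\beta)Q,\qquad \Lambda Q=(n+2)f,\qquad\Lambda(ef)=nf.\]
With Lemma \ref{lem:prim} this gives
\[\Lambda a=2k(n-1)f,\qquad\Lambda'a'=2k(n-1)e.\]
From \eqref{eq:fujiki} one reads off
\begin{gather*}
E(f^2)=m,\qquad E(e^2f)=mn,\qquad E(f^2e_if_i)=m(n-2),\\
E(Qe)=E(Qf)=m(n+2),\qquad E(Qf^2)=m(n-2)(n+2).
\end{gather*}
Hence $E(y(f))=mk$, $E(f\,y(f))=mk(n-2)$ and $E(ae)=2mk(n-1)$. Lemma \ref{lem:wick} now yields
\[D=2mk^2(n-1)(2n-3).\]

On the other hand, $a$ and $a'$ have the same component in $M$. For $\tau=e_i,f_i$, the component of $\Lambda y(\tau)$ in $M$ is $kf\tau$. By Lemma \ref{lem:prim},
\[D=E(a^2)-2mk^2(n-2).\]
Thus $E(a^2)=2mk^2(2n^2-4n+1)$, while $E((\Lambda a)^2)=4mk^2(n-1)^2$. The difference is $2mk^2$. \qed

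\section{Deformations of the tangent bundle}\label{sec:tangent}

\subsection{Traces}\label{ss:traces}
Let $V$ be a symplectic vector space, with contraction $\Lambda$ on $\bigwedge^*V$. Put $\{a,b\}=\Lambda(ab)-\Lambda(a)b-a\Lambda(b)$. The map $a\mapsto\{a,\cdot\}$ identifies $\bigwedge^2V$ with the self-adjoint endomorphisms of $V$. Under this identification
\[\{a,b\}=\pm(a\circ b+b\circ a),\qquad \tfrac12\Lambda^2(a^2)=(\Lambda a)^2-\tfrac12\tr(a\circ a).\]
The signs denoted by $\pm$ here and below are universal, and their values play no role.

We apply this to $V=\Omega^1_X\cong T_X$, with $\sigma\in N_\C$ and $(e,f)=(\sigma,\bar\sigma)$. Write $u=u_0$ and $v=u_1$, viewed in $H^1(\End T_X)$. A class $\tau\in H^{1,1}$ gives $\tau\colon\cO_X\to T_X[1]$ and $\tau^\flat\colon T_X\to\cO_X[1]$. Put
\[\kappa(\tau,\tau')=\tau\circ\tau'^\flat-\tau'\circ\tau^\flat,\qquad\kappa=\kappa(e_2,e_3),\qquad\kappa'=\kappa(f_2,f_3).\]
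These classes, like $u\circ u$ and $v\circ v$, lie in $H^2(\mathfrak{sp}(T_X))$. Write $\langle x,x'\rangle=E(\tr x\circ x')/m$.

\begin{lemma}\label{lem:gram}
We have
\[\langle u\circ u,v\circ v\rangle=\pm2k^2,\quad\langle u\circ u,\kappa'\rangle=\pm2k,\quad\langle\kappa,v\circ v\rangle=\pm2k,\quad\langle\kappa,\kappa'\rangle=\pm2 .\]
\end{lemma}

\begin{proof}
As $u$ and $v$ are odd, $a=\pm(u\circ v-v\circ u)$. Graded cyclicity of the trace gives $\tr(a\circ a)=2\tr(u\circ u\circ v\circ v)$. So the first formula is Proposition \ref{prop:key}.

Next, $\tr(u\circ u\circ\kappa')$ is $\pm2$ times the contraction of $u\circ f_2=\pm\Lambda(f_2u)$ with $u\circ f_3=\pm\Lambda(f_3u)$. Now use \eqref{eq:cliff} and $E(y(f))=mk$. The third formula is proved in the same way. The last follows from $\tau^\flat\circ\tau'=\pm\Lambda(\tau\tau')=\pm(\tau,\tau')f$.
\end{proof}

\subsection{Positivity}
Fix a hyperk\"ahler structure $(I,J,K)$ with K\"ahler class $\omega$. For a tensor $x$ put $x^*=J(\bar x)$. This operation is antilinear and multiplicative. It preserves types and harmonic forms, and we may take $\sigma^*=\sigma$. On cohomology, $J$ lies in the spin group of $\langle\omega,\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$.

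\begin{lemma}\label{lem:HR}
Consider the $\mathfrak{sp}(T_X)$-valued $(0,2)$-forms $x$ such that $x$ and $x^*$ are $\bar\partial$-closed. Then $\langle x,x'^*\rangle$ is a definite Hermitian form on their Dolbeault classes.
\end{lemma}

\begin{proof}
The bundle $\mathfrak{sp}(T_X)$ is hyperholomorphic. So its $\bar\partial$-harmonic $(0,q)$-forms are preserved by $*$ and by contraction with $\bar\sigma^{-1}$ \cite{VerHH}. These are consequences of local identities, and hold on orbifolds too.

By Stokes' theorem we may replace $x$, and then $x'$, by its harmonic part. The contraction of a harmonic form is then a holomorphic section of $\mathfrak{sp}(T_X)$. It is parallel, and hence zero because the holonomy is $\mathrm{Sp}(n)$. So the harmonic forms are pointwise primitive for $\bar\sigma$. On such forms $\tr(x\circ x^*)\,\sigma^n\bar\sigma^{n-2}$ is a fixed nonzero multiple of $|x|^2$ times the volume form.
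\end{proof}

From now on let $N$ contain $\omega$, $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$. Then $*$ preserves $N_\C$ and the plane $S^{2,1}$. On this plane it has square $-1$.

\begin{theorem}\label{thm:B}
Let $0\neq u\in S^{2,1}$. Then $u\circ u$ is a nonzero multiple of $\kappa(e_2,e_3)$, where $e_2,e_3$ span the plane $u\wedge S^{1,2}\subset H^{1,1}$. In particular $u\circ u\neq0$.
\end{theorem}

\begin{proof}
Put $v=u^*$ and scale the isomorphism $\bigwedge^2S_\C\cong N_\C$ so that $u\wedge v=\sigma$. Complete $u,v$ to an adapted basis, and use harmonic representatives. Then $v\circ v=(u\circ u)^*$. The operation $*$ maps $\langle e_2,e_3\rangle=u\wedge S^{1,2}$ onto $\langle f_2,f_3\rangle=v\wedge S^{1,2}$, so $\kappa'$ is a nonzero multiple of $\kappa^*$.

By Lemma \ref{lem:gram}, the Cauchy--Schwarz inequality for $u\circ u$ and $\kappa$ is an equality. Hence $u\circ u=\pm k\kappa\neq0$.
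\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Suppose that $H^3(X,\R)$ contains two isomorphic irreducible $\mathfrak{so}(N)$-modules, that is, a submodule $S\otimes\R^2$. Apply Theorem \ref{thm:B} to $S\otimes\psi$ for each nonzero $\psi\in\R^2$. Its proof shows that
\[(u\psi)\circ(u\psi)=c(\psi)\,\kappa_u\qquad(u\in S^{2,1}),\]
where $\kappa_u$ does not depend on $\psi$ and is nonzero for $u\neq0$. Here $c(\psi)$ is the constant of \S\ref{ss:spin}, for a fixed real isomorphism $\bigwedge^2S\cong N$. It is a real quadratic form in $\psi$ with no nontrivial zeros, so it is definite.

Choose $\psi_1,\psi_2$ orthogonal for $c$, with $c(\psi_1)=c(\psi_2)\neq0$. Write $[x,z]=x\circ z+z\circ x$. Then
\[(u\psi_1)\circ(u\psi_1)=(u\psi_2)\circ(u\psi_2),\qquad[u\psi_1,u\psi_2]=0\]
for all $u$. Polarizing the second identity gives $[u\psi_1,u^*\psi_2]=-[u^*\psi_1,u\psi_2]$.

Put $x=u\psi_1$ and $z=u^*\psi_2$. The identities above say that $z\circ z=(x\circ x)^*$ and $[x,z]=[x,z]^*$ in cohomology. By cyclicity of the trace,
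\[\langle[x,z],[x,z]\rangle=-2\langle x\circ x,z\circ z\rangle .\]
Since $x\circ x\neq0$, this contradicts Lemma \ref{lem:HR}.

So $\R^4$ and its dual each occur at most once, and $b_3\in\{4,8\}$. If $b_2=7$, the spin representation has dimension $8$. If $b_2\geq8$, then $H^3(X,\R)$ is a real spinor module for $\mathfrak{so}(3,5)$. The two half-spin representations of this algebra have dimension $8$ and are complex conjugate to each other. This would give $b_3\geq16$. \qed

\section{Lagrangian fibrations and lines}\label{sec:lines}

From here on $X$ is a manifold as in Theorem \ref{thm:C}, and $\pi\colon X\to B=\PP^n$ satisfies (H). By Theorem \ref{thm:A} we have $(b_2,b_3)=(7,8)$. All sheaves below underlie complexes of mixed Hodge modules \cite{Saito}. Intersection complexes are normalized to begin in degree $0$, and $j$ denotes the inclusion of a suitable dense open set.

\subsection{A very general fibration}\label{ss:general}
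The fibration deforms along with $\ell=c_1(\pi^*\cO(1))$ \cite{MatDef}. Condition (H) is open. Indeed, it says that $H^3$ vanishes on all fibers over some plane, and each fiber is a retract of a neighbourhood.

We may therefore assume that $X$ is projective, that $\mathrm{NS}(X)_\Q=\langle\ell,\eta\rangle$, and that $T=\langle\ell,\eta\rangle^\perp$ has a very general period. After rescaling $(\,,)$ we take $(\eta,\ell)$ to be a rational hyperbolic pair.

\subsubsection{}
Write $R\pi_*\Q=\bigoplus P_i[-i]$ with $P_i[n]$ perverse. The eigenspaces of $[L_\eta,\Lambda_\ell]$ split the perverse filtration, with $H^*(B,P_i)$ corresponding to the eigenvalue $i-n$ \cite{SY}. By uniqueness of $\mathfrak{sl}_2$-triples, $\Lambda_\ell$ acts on the associated graded as the dual of the relative Lefschetz operator. We have
\[T=H^1(B,P_1),\qquad H^3=U\oplus U',\qquad U=H^2(B,P_1),\quad U'=H^1(B,P_2).\]
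Both $U$ and $U'$ are four-dimensional spin modules for $\mathfrak{so}(T)$. They are thus isomorphic simple Hodge structures, and $\bigwedge^2U\cong T\oplus\Q$.

\subsubsection{}
Let $\V=R^1\pi_*\Q$ on the smooth locus, and let $\Delta$ be the discriminant. We use the following known facts.
\begin{enumerate}
\item The class $\ell$ is primitive, and the fibers over general points of $\Delta$ are reduced \cite{KV,KOS}.
\item The local monodromy $\gamma$ of $\V$ at such a point is a transvection, or has order $3$, $4$ or $6$ with $\operatorname{rk}(\gamma-1)=2$. The normalized components of the fiber are $\PP^1$-bundles over abelian varieties. See \cite{HO} and \cite[Lemma 2.2]{FWZ}.
\item We have $\mathrm{IH}^1(B,\V)=T$ \cite[Lemma 2.5]{FWZ}.
\item The local system $\V_\R$ is irreducible, and the period map is constant or generically finite \cite{Bakker}.
\end{enumerate}
The lemmas quoted from \cite{FWZ} do not use the standing assumption $n\geq6$ of that paper. The division algebra $\End\V_\R$ acts on $T_\R$, which has odd dimension. So $\V_\C$ is irreducible, and the period map is generically finite.

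\begin{remark}\label{rem:H}
Let $X$ be any projective hyperk\"ahler manifold with a Lagrangian fibration, and let $X_b$ be an integral fiber. Its smooth locus is a single Hamiltonian orbit $T_b^*B/\Gamma_b$, and $\Gamma_b\otimes\Q=H_c^{2n-1}(X_b^{\mathrm{sm}},\Q)$ surjects onto $H^{2n-1}(X_b,\Q)$. A nonzero period stays nonzero on nearby fibers. So $H^{2n-1}(X_b)$ and $H^{2n}(X_b)$ inject into the cohomology of a nearby smooth fiber.

It follows that the stalks at $b$ of $P_1\cong P_{2n-1}$ and $P_2\cong P_{2n-2}$ lie in degree $0$. Hence $H^3(X)$ restricts to zero on $X_b$. In particular, integrality of the fibers outside codimension three implies (H).
\end{remark}

\subsection{The identity over a plane}
Let $\Pi\subset B$ be a very general plane, and let $\cV$ be the intersection complex of $\V$ on $\Pi$. The ring $\mathcal R=H^*(\Pi,j_*\End\V)$ maps to $\operatorname{Ext}^*(\cV,\cV)$.

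By (H), the restriction to $\Pi$ of a class $u\in U'$ comes from $H^1(\Pi,j_*\bigwedge^2\V)\subset\mathcal R^1$. Likewise $T$ comes from $H^1(\Pi,j_*\V)$, since the fibers are Lagrangian. Define $\kappa(\tau,\tau')\in\mathcal R^2$ for $\tau,\tau'\in T_\C$ as in \S\ref{ss:traces}.

\begin{prop}\label{prop:plane}
There are a nonzero $u\in U'$ of type $(2,1)$ and a nonzero isotropic $\tau\in T^{1,1}$ such that $u\circ\sigma=u\circ\tau=0$ in $H^2(\Pi,\cV)$, and $u\circ u$ is a nonzero multiple of $\kappa(\sigma,\tau)$ in $\mathcal R^2$.
\end{prop}

\begin{proof}
Choose $N$ containing $\eta,\ell,\operatorname{Re}\sigma,\operatorname{Im}\sigma$, and take $(e,f)=(\eta,\ell)$. The plane $S\cap U'$ is spanned by a class $u$ of type $(2,1)$ and by $v=\bar u$. Complete these to an adapted basis. We have $\Lambda(\sigma u)\in H^{3,0}=0$, so $\langle e_2,e_3\rangle=\langle\sigma,\tau\rangle$ with $\tau$ as stated, and $\langle f_2,f_3\rangle$ is the conjugate plane.

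Over $\Pi$, the classes $u$, $v$ and those of $T$ vanish on every fiber. The Leray spectral sequence is multiplicative, so their products are computed on the perverse graded pieces in $H^*(\Pi,j_*\bigwedge^*\V)$. There $\Lambda$ is the fiberwise contraction. On the classes which occur in Lemma \ref{lem:gram}, $E/m$ is the complete fiberwise contraction followed by integration over $\Pi$. The proof of that lemma therefore applies to $\V$, with $\langle x,x'\rangle=\int_\Pi\tr x\circ x'$. The vanishing of $u\circ\sigma$ and $u\circ\tau$ is \eqref{eq:cliff}.

The images of $u\circ u$ and $\kappa(\sigma,\tau)$ in $\mathrm{IH}^2(\Pi,\mathfrak{sp}\V)$ have the same Hodge type. They are primitive, because $\mathfrak{sp}\V$ has no invariants. The Hodge--Riemann relations and the equality case of Cauchy--Schwarz show that they are proportional, with a nonzero factor.

Finally, the kernel of $\mathcal R^2\to\mathrm{IH}^2(\Pi,\End\V)$ comes from stalks in degree one, so it has weights at most $1$. Our two classes lie in a pure substructure of weight $2$. Hence the relation holds in $\mathcal R^2$.
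\end{proof}

\subsection{The Radon transform}
Let $p,q$ be the projections from the incidence variety to $\Pi$ and to the dual plane $\Pi^\vee$. By Brylinski's theorem \cite{Bry},
\[Rq_*p^*\cV=(T\oplus\cW)[-1],\]
where $T$ is constant and $\cW[2]$ is an absolutely simple nonconstant perverse sheaf. Modulo constant sheaves, $\cV$ is recovered from $\cW$ by the inverse transform.

\subsubsection{}
The sheaf $\cW$ has full support. Otherwise it is supported on a curve $C$, and modulo constants $\V_b$ is the sum of its stalks over $C\cap b^\vee$. If $\deg C\geq2$, the monodromy around the dual curve has the eigenvalue $-1$. If $\deg C=1$, then $\V$ is constant along a pencil of lines. Both are excluded by \S\ref{ss:general}.

So $\cW$ is the intersection complex of an absolutely irreducible local system $\W$. As in \cite[\S2.3]{FWZ}, $\W$ has finite monodromy. Indeed, $R^i\pi_*\cO_X=\Omega^i_B$ \cite{Mat05} gives $h^{2,0}(\pi^{-1}l)=1$ for a general line $l$, so $\W$ has type $(1,1)$.

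Let $W$ be a fiber of $\W_\C$ and let $G$ be the monodromy group. Let $Z\to\Pi^\vee$ be a $G$-equivariant resolution of the associated Galois cover. Transposes are taken in a real orthonormal basis of $W$.

Let $h$ be the hyperplane class of $\Pi^\vee$. We have $H^3(p^*\cV)=T\ell\oplus Th$, and $Th=H^2(\Pi^\vee,T)$. Taking the $\cW$-component of $t\ell$ therefore gives an isomorphism
\[w\colon T\xrightarrow{\ \sim\ }\mathrm{IH}^2(\Pi^\vee,\W).\]
Also $\mathrm{IH}^1(\Pi^\vee,\W)=H^2(\Pi,\cV)$.

\begin{prop}\label{prop:forms}
There are $G$-equivariant holomorphic $1$-forms $\Theta$, $\theta$, $\theta'$ on $Z$ such that
\[\Theta\wedge\Theta+\theta\wedge\theta^t=0,\qquad\Theta\wedge\theta=0,\qquad\Theta\wedge\theta'\neq0.\]
Here $\Theta$ takes values in the symmetric endomorphisms of $W$. The forms $\theta$ and $\theta'$ are nonzero, take values in $W$, and lie in a copy of $U$ inside $\mathrm{IH}^1(\Pi^\vee,\W)$.
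\end{prop}

\begin{proof}
The class $u$ acts on $T\oplus\cW$ by a self-adjoint matrix of classes of degree one. Its $(T,T)$-entry vanishes. Call the other entries $\Theta\in\operatorname{Ext}^1(\cW,\cW)$ and $\vartheta\colon T_\C\to H^1(\cW)$, so that $\vartheta(t)=u\circ t$. By their Hodge types, $\Theta$ and the $\vartheta(t)$ with $t\in T^{1,1}$ are holomorphic forms on $Z$.

The class $\kappa(\sigma,\tau)$ factors through the constant sheaf, whose transform is $\Q\oplus\Q[-2]$. There are no nonzero morphisms between $\cW$ and $\Q$. So the $(\cW,\cW)$-entry of $\kappa(\sigma,\tau)$ is zero. Its entry from $T$ to $\cW$ is, up to a nonzero factor,
\[t\mapsto(\tau,t)w(\sigma)\pm(\sigma,t)w(\tau).\]

Complete $\sigma,\bar\sigma,\tau,\bar\tau$ to a basis of $T_\C$ by an orthogonal vector $t_0$. We have $\vartheta(\sigma)=\vartheta(\tau)=0$. So the $(\cW,\cW)$-entry of $u\circ u$ is $\Theta\wedge\Theta+\theta\wedge\theta^t$, for a suitable nonzero multiple $\theta$ of $\vartheta(t_0)$. Put $\theta'=\vartheta(\bar\tau)$. The three relations now follow from Proposition \ref{prop:plane}. They hold for forms, because holomorphic $2$-forms on $Z$ inject into the cohomology of any dense open subset.

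Finally, $\ell\wedge t_0\colon U'\to U$ is bijective, and $U$ restricts injectively to $\Pi$ by weak Lefschetz. Hence $\theta\neq0$.
\end{proof}

\subsection{Local behaviour}

\begin{lemma}\label{lem:noU}
For no line $l\subset\Pi$ is $U$ a subquotient of the mixed Hodge structure $H^2(l,\cV)$.
\end{lemma}

\begin{proof}
This group is a quotient of the coinvariants of $j_*\V$ on an open part of $l$. Since $\Pi$ is very general, an offending line moves in a family of offending lines of dimension at least $2n-4$.

Suppose that these lines cover $B$. Then a very general fiber of $\V$ contains $U$. Its $U$-isotypic part is monodromy invariant, so it is the whole fiber. This makes the period map constant, which is impossible.

Otherwise the lines cover a hypersurface. By Segre's theorem, a hypersurface with a $(2n-4)$-dimensional family of lines is a hyperplane $\xi$. Then $l$ is a general line of $\xi$. Let $Y\to\xi$ be a smooth projective model of the family of Albanese torsors of the normalized fibers over $\xi$. By Zariski's theorem on fundamental groups, the weight one part of $j_*\V|_\xi$ has $U$ as a constant summand. So an abelian surface acts on a suitable model $Y$, by translations along the fibers.

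The form $\sigma$ descends to $Y$, where its kernel has dimension at most one. Contracting it with the vector fields of the action gives holomorphic $1$-forms on $Y$. These are the periods of $\sigma$ along invariant cycles, so they are pulled back from $\xi\cong\PP^{n-1}$, and they vanish. The kernel thus has dimension at least two, a contradiction.
\end{proof}

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item The forms $\Theta$ and $\theta$ vanish on every curve contracted by $Z\to\Pi^\vee$.
\item Let $R\subset Z$ be a noncontracted curve, and let $\gamma$ generate its inertia group. Then $\Theta|_R$ is scalar on each eigenspace $W_\lambda$ of $\gamma$ with $\lambda\neq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(2) The spaces $W_\lambda$ are the vanishing cycles of $\cW$ along the image of $R$. There are two cases.

If this image is dual to a component of $\Delta\cap\Pi$, its general point is a simple tangent. By Thom--Sebastiani, the vanishing cycles are those of $\V$ with the monodromy multiplied by $-1$. By \S\ref{ss:general}(2), each $W_\lambda$ has dimension at most one.

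Otherwise the image is the pencil of lines through a point $b$. The vanishing cycles then depend functorially on the germ of $\cV$ at $b$. The class $u\in\mathcal R^1$ is zero near $b$, so $\Theta|_R$ is zero on $W_\lambda$.

(1) It suffices to show that the classes of $\Theta$ and $\theta$ vanish on a small ball around each $l\in\Pi^\vee$. On such a ball $\cW$ is the sum of a constant sheaf and a complex $\cW'$ with no constant subobject or quotient. The class $\theta$, and the entries of $\Theta$ from the constant part to $\cW'$, lie in the stalk $\mathcal H^1(\cW)_l=H^2(l,\cV)$. They vanish by Lemma \ref{lem:noU}. By symmetry, only the $(\cW',\cW')$-entry remains.

Let $\mathcal Q$ be the cokernel of $j_*\V\otimes j_*\V\to j_*\End\V$. If $l\not\subset\Delta$, then $\mathcal Q|_l$ has finite support. If $l\subset\Delta$, then on an open part of $l$ it is constant of weight zero, spanned by the identity and the local monodromy. In both cases $H^1(l,\mathcal Q)$ has no part of weight one. So $u|_l$ comes from $H^1_c(l^\circ,j_*\V\otimes j_*\V)$, where $l^\circ$ is the complement of finitely many points.

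Take a thin tube around $l$, and let $\iota$ be the inclusion of the complement of small closed balls around these points. The local system $j_*\V|_{l^\circ}$ extends over this complement to a local subsystem $\V_0\subset j_*\V$. On the tube, $u$ factors as
\[\cV\to\iota_!\V_0[1]\to\cV[1].\]
Near $l$, the complex $Rq_*p^*\iota_!\V_0$ has constant cohomology, in degrees $1$ and $2$. So $\Theta\colon\cW\to\cW[1]$ factors locally through a sum of copies of $\Q$ and $\Q[1]$. Its $(\cW',\cW')$-entry is therefore zero.
\end{proof}

\section{Diagonalizing the Higgs field}\label{sec:diag}

There is no nonzero $G$-invariant holomorphic $2$-form on $Z$. Hence, by Proposition \ref{prop:forms}, the matrix
\[\widetilde\Theta=\begin{pmatrix}\Theta&\theta\\ \theta^t&0\end{pmatrix}\]
of $1$-forms, acting on $W\oplus\C$, satisfies $\widetilde\Theta\wedge\widetilde\Theta=0$.

\begin{prop}\label{prop:diag}
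The matrix $\widetilde\Theta$ is diagonal in a constant basis of $W\oplus\C$.
\end{prop}

\subsection{Conjugating the eigenvalues}

\begin{lemma}\label{lem:Phi}
Let $\Xi$ be a square matrix of holomorphic $1$-forms on a smooth projective variety $Z$, with $\Xi\wedge\Xi=0$. There is a matrix $\Phi(\Xi)$ of classes in $H^1(Z,\cO_Z)$ with the following properties.
\begin{enumerate}
\item It is compatible with pullback, direct sums, transposition and constant changes of basis. For a scalar form $\alpha$ we have $\Phi(\alpha)=\bar\alpha$.
\item We have $\Phi\wedge\Xi+\Xi\wedge\Phi=0$ in cohomology.
\item If $Z$ is a curve and the $\alpha_i$ are the eigenvalues of $\Xi$, then $\int\tr(\Xi\wedge\Phi)=\int\sum\alpha_i\wedge\bar\alpha_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrices $\Xi(v)$, for local vector fields $v$, generate a commutative $\cO_Z$-algebra $\mathcal S$. Its spectrum $\Sigma\subset T^*Z$ is finite over $Z$. The tautological form is closed on a resolution of any subvariety of $\Sigma$. By Stokes' theorem its periods define a class in $H^1(\Sigma,\C)$.

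Let $\Phi$ be the image of the conjugate class under $H^1(\Sigma,\C)\to H^1(\Sigma,\cO_\Sigma)=H^1(Z,\mathcal S)$, viewed as a matrix. Property (1) follows from the construction, and (2) holds because $\mathcal S$ commutes with $\Xi$. For (3), the trace of $\Xi s$, with $s\in\mathcal S$, is computed on the normalized components of $\Sigma$, counted with their multiplicities as eigenvalues.
\end{proof}

\subsection{A vanishing lemma}
The next lemma is a Barth--Lefschetz statement. It is proved by Deligne's reduction of the diagonal to a linear section; see \cite{FL}.

\begin{lemma}\label{lem:barth}
Let $\Psi\in H^{0,1}(Z)\otimes\End W$ be $G$-invariant. Suppose that it vanishes on the contracted curves, and that $\Psi|_R$ vanishes on $W_\lambda$ for all $R$ and $\lambda\neq1$ as in Lemma \ref{lem:local}. Then $\Psi=0$.
\end{lemma}

\begin{proof}
By the first assumption and strictness for weights, $\Psi$ comes from $H^1(\Pi^\vee,j_*\End\W)$. The cokernel of $j_*\W\otimes j_*\W\to j_*\End\W$ is supported on the branch curve, with general stalks $\bigoplus_{\lambda\neq1}\End W_\lambda$. The weight one part of its $H^1$ is detected on the curves $R$. So $\Psi$ comes from $H^1(j_*\W\otimes j_*\W)$, which injects into $H^1(\cW\otimes\cW)$. We show that this last group is zero.

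The open set $\Omega=\{[x:x']\in\PP^5\mid x,x'\neq0\}$ is a $\C^*$-bundle over $\Pi^\vee\times\Pi^\vee$. Let $\mathcal K$ be the derived direct image to $\PP^5$ of the pullback of $\cW\boxtimes\cW$ to $\Omega$. Since $H^0(\cW)=0$, the K\"unneth formula and the Gysin sequence give $H^1(\PP^5,\mathcal K)=0$.

The complex $\mathcal K[5]$ lies in nonnegative perverse degrees. The complement of the plane $\{x=x'\}$ is a union of three affine open sets. By Artin vanishing, $\mathcal K$ has no compactly supported cohomology on this complement in degrees at most $2$. Hence $H^1(\cW\otimes\cW)=H^1(\PP^5,\mathcal K)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:diag}}
We compute in the cohomology of $Z$ and omit wedge signs. Let $\Phi=\Phi(\widetilde\Theta)$. By Lemmas \ref{lem:local} and \ref{lem:Phi}(1), the difference between the $(W,W)$-block of $\Phi$ and $\bar\Theta$ satisfies the assumptions of Lemma \ref{lem:barth}. Thus
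\[\Phi=\begin{pmatrix}\bar\Theta&\varphi\\ \varphi^t&0\end{pmatrix}\]
for some $\varphi$. Lemma \ref{lem:Phi}(2) gives
\begin{equation}\label{eq:comm}
\bar\Theta\Theta+\Theta\bar\Theta=-\varphi\theta^t-\theta\varphi^t,\qquad\bar\Theta\theta+\Theta\varphi=0 .
\end{equation}

\subsubsection{}
We first show that $\varphi=\mu\bar\theta$ for a constant $\mu$. The left side of the first equation is real, so
\[\varphi\theta^t+\theta\varphi^t=\bar\varphi\bar\theta^t+\bar\theta\bar\varphi^t.\]
Let $\zeta$ be any equivariant $W$-valued holomorphic $1$-form. Multiplying by $\bar\zeta^t$ on the left and by $\theta$ on the right gives
\[(\bar\zeta^t\theta)(\varphi^t\theta)=(\bar\zeta^t\bar\varphi)(\bar\theta^t\theta).\]
A class $\bar\zeta^t\theta$ is $G$-invariant and vanishes on the contracted curves. It is therefore a multiple of $h$, and the coefficient is proportional to the Hodge inner product of $\theta$ and $\zeta$. So every $\zeta$ orthogonal to $\theta$ is orthogonal to $\bar\varphi$, which proves the claim.

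\subsubsection{}
Next we show that $\mu=1$. Put $x=\bar\Theta\theta$. From $\theta^t\Theta=0$, $\bar\Theta\bar\Theta=-\bar\theta\bar\theta^t$ and \eqref{eq:comm} we get
\[x^tx=-(\theta^t\bar\theta)^2,\qquad x^t\bar x=-\theta^t(\bar\Theta\Theta+\Theta\bar\Theta)\bar\theta=\mu(\theta^t\bar\theta)^2 .\]
Here $\int(\theta^t\bar\theta)^2<0$, because $i\theta^t\bar\theta$ is a positive multiple of $h$. In particular $x\neq0$.

The entries of $x$ have type $(1,1)$, and they are orthogonal to $h$ because $W^G=0$. The Hodge index theorem gives $\int x^t\bar x<0$, so $\mu>0$. The second equation of \eqref{eq:comm} reads $x+\mu\bar x=0$, so $|\mu|=1$. Hence $\mu=1$.

\subsubsection{}
Thus $\Phi$ is the class of the Hermitian adjoint of $\widetilde\Theta$. Apply Lemma \ref{lem:Phi}(3) to the preimage of a general line of $\Pi^\vee$. On this curve
\[\int\|\widetilde\Theta\|^2=\int\sum|\alpha_i|^2 .\]
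By the equality case of Schur's inequality, $\widetilde\Theta(v)$ is normal for $v$ tangent to the curve. By density it is normal for every tangent vector $v$ of $Z$. These matrices commute at each point, so they also commute with each other's adjoints.

Write $\widetilde\Theta=\sum B_i\beta_i$ in a basis $\beta_i$ of $H^0(\Omega^1_Z)$. The tensors $\beta_i\otimes\bar\beta_j$ are linearly independent over $\C$. Hence every $B_i$ commutes with the adjoint of every $B_j$. So the $B_i$ are commuting normal matrices. \qed

\section{The abelian surface}\label{sec:surface}

\subsection{Construction}
Decompose $W\oplus\C$ into eigenspaces of $\widetilde\Theta$, indexed by holomorphic $1$-forms $\alpha$ on $Z$. Write the basis vector of $\C$ as $\sum\epsilon_\alpha$. The group $G$ permutes the vectors $\epsilon_\alpha$.

Since $\theta=\sum\alpha\epsilon_\alpha\neq0$, some $\alpha\neq0$ has $\epsilon_\alpha\neq0$. This form is not $G$-invariant, so the orbit of $\epsilon_\alpha$ spans a nontrivial permutation representation. As $W$ is irreducible, this representation is all of $W\oplus\C$. Let $Y_\Pi$ be a resolution of the quotient of $Z$ by the stabilizer of $\alpha$.

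\begin{lemma}
The surface $Y_\Pi$ is birational to an abelian surface $A$ with $H^1(A,\Q)\cong U$. In particular $A$ has Picard number one.
\end{lemma}

\begin{proof}
The isomorphism $w$ gives $p_g(Y_\Pi)=1$. Let $\alpha'$ be the $\epsilon_\alpha$-component of $\theta'$. Then $\alpha\wedge\alpha'\neq0$, because $\Theta\wedge\theta'\neq0$.

For any holomorphic $1$-form $\beta$ on $Y_\Pi$, the forms $\beta\wedge\alpha$ and $\beta\wedge\alpha'$ are constant multiples of $\alpha\wedge\alpha'$. So $\beta\in\langle\alpha,\alpha'\rangle$. Hence $H^1(Y_\Pi,\Q)=U$ and $\chi(\cO)=0$, and $Y_\Pi$ is generically finite over a simple abelian surface. It is therefore not ruled, not elliptic and not of general type. The classification of surfaces gives the lemma.
\end{proof}

\subsection{The linear system}

\begin{lemma}
The base $B$ is a linear system of curves $C_b$ on $A$, without fixed components. Moreover $\V_b\cong H^1(\widetilde C_b,\Q)/H^1(A,\Q)$, where $\widetilde C_b$ is the normalization.
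\end{lemma}

\begin{proof}
The local system $\W$ is defined on an open subset of the Grassmannian $\Gr$ of lines in $B$. An irreducible finite cover of $\Gr$ stays irreducible over a general $\Pi^\vee$. Indeed, the components of these restrictions form a cover of the Grassmannian of planes. This cover is unramified in codimension one, hence trivial.

So $Y_\Pi\to\Pi^\vee$ extends to a cover $Y\to\Gr$, which we take smooth and projective, and $H_1(Y_\Pi,\Z)\to H_1(Y,\Z)$ is onto. The classes of $U$ are defined on all of $B$, so they give $1$-forms on $Y$. Hence $A$ is the Albanese variety of $Y$. The variety of pairs $(z,\Pi)$ with $z\in Y_\Pi$ is birational to the product of $A$ and a Grassmannian. Therefore every holomorphic $2$-form on $Y$ comes from $A$.

The class $\sigma\ell$ extends $w(\sigma)$ to a nonzero $2$-form on $Y$. Over the lines through a general point $b$, the universal line has a section of class $\ell-h$ on which $\sigma$ vanishes. There $\sigma\ell=\sigma h$, so $w(\sigma)=0$. This part of $Y$ therefore maps to a curve in $A$.

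It follows that the preimage $C_b\subset A$ of the line $b^\vee$ under $A\dashrightarrow\Pi^\vee$ does not depend on the plane $\Pi\ni b$. The map $b\mapsto C_b$ is linear and injective on general planes, hence on $B$. The formula for $\V$ is Radon inversion.
\end{proof}

Let $H$ be the class of $C_b$. The geometric genus of $C_b$ is $n+2$.

\begin{lemma}
We have $B=|H|$ and $H^2=2n+2$.
\end{lemma}

\begin{proof}
Let $A'\to A$ be the minimal sequence of blowups which removes the base points, with multiplicities $m_i$. Let $H'$ be the class of the resulting free system, and put $\nu=K_{A'}H'=\sum m_i$. Then $H'^2=2n+2-\nu$. By Kawamata--Viehweg vanishing $h^0(K_{A'}+H')=n+1$. So the exceptional divisor $K_{A'}$ is the fixed part of $|K_{A'}+H'|$. Suppose that $\nu>0$.

On a general member, $H'$ is special and has at least $n$ sections. Clifford's theorem gives $\nu\leq4$, with equality only if the member is hyperelliptic. Hyperelliptic curves in $A$ are rigid up to translation, because the Kummer surface is not uniruled. So they do not move in a linear system. Hence $\nu\leq3$ and $H'^2\geq5$.

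By Reider's theorem \cite{Reider}, each base point of $|K_{A'}+H'|$ lies on a curve of $H'$-degree at most one. There are only finitely many such curves, so every $(-1)$-curve has degree one. Thus either all $m_i$ equal $1$, or $(m_1,m_2)=(2,1)$.

In the first case $H^2=2n+2$, so $B=|H|$. This system is free by Reider's theorem on $A$, a contradiction. In the second case $H^2=2n+4\geq10$, so $H$ is very ample. But $B$ is then a hyperplane of $|H|$ all of whose members are singular at one point, which is again impossible. So $\nu=0$, and the lemma follows.
\end{proof}

For $n\geq4$ the class $H$ is very ample. For $n=3$ it is not of type $(2,2)$: otherwise $A\to\Pi^\vee$ would factor through the Kummer surface, and $W$ would be reducible. So it has type $(1,4)$. Since $A$ is very general, $|H|$ then maps $A$ birationally onto an octic, and is an immersion away from finitely many pinch points \cite{BLS}. In all cases the discriminant of $|H|$ is irreducible, and a general pencil is a Lefschetz pencil with irreducible fibers.

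\subsection{Proof of Theorem \ref{thm:C}}
Let $B_1\subset B$ be the complement of a sufficiently large closed subset of codimension two, and put $X_1=\pi^{-1}B_1$.

\subsubsection{The lattice}
Put $\Gamma=H_1(X_b,\Z)$ and $\Gamma_0=\ker(H_1(C_b,\Z)\to H_1(A,\Z))$. These are lattices in the same rational local system. The lattice $\Gamma_0$ is generated by the vanishing cycles, which form one orbit up to sign. After rescaling, these are primitive vectors of $\Gamma$, so $\Gamma_0\subset\Gamma$.

Suppose that a prime $l$ divides the index. A nonzero map $\Gamma/\Gamma_0\to\Z/l$ defines a nonzero section of $R^1\pi_*(\Z/l)$ over $B_1$. But $H^1(X_1,\Z/l)=0$, and $H^2(B_1,\Z/l)\to H^2(X_1,\Z/l)$ is injective because $\ell$ is primitive. This contradicts the Leray spectral sequence. Hence $\Gamma=\Gamma_0$.

An absolutely irreducible local system carries at most one polarizable variation of Hodge structure of type $(1,0),(0,1)$. So the smooth locus of $X_1\to B_1$ is a torsor under the N\'eron model
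\[\mathcal P=\ker(\mathcal J\to A),\]
where $\mathcal J$ is the relative Jacobian of the curves $C_b$.

\subsubsection{The torsor}
The class of this torsor has finite order, so it lifts to some $x\in H^1(B_1,\mathcal P_{\rm tors})$. Since $\operatorname{Pic}^0(A)\subset\mathcal J$ surjects onto $A$, this group injects into $H^1(B_1,\mathcal J_{\rm tors})$. By Zariski's theorem, the latter injects into the corresponding group over a general line. That group is
\[(F^\perp/\Z F)\otimes\Q/\Z .\]
Here $F=H-\sum\varepsilon_i$ is the fiber class on the blowup of $A$ in the $2n+2$ base points of the pencil, and the $\varepsilon_i$ are the exceptional classes.

The image of $x$ is represented by $t+\sum c_i\varepsilon_i$, with $t\in T$ and $\sum c_i=0$. It is invariant under moving the line, which induces all permutations of the $\varepsilon_i$. So $c_i-c_j\in\Z$ for all $i,j$. Hence $x=t+dx_1$ for some $d\in\Z$, where
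\[x_1=\varepsilon_1-\frac1{2n+2}\sum\varepsilon_i .\]
Up to sign, $x_1$ is the class of the torsor of $(2n+2)$-th roots of $H|_{C_b}$. This torsor induces $\operatorname{Pic}^1$.

The image of $t$ in the analytic group $H^1(B_1,\mathcal P)$ is the exponential of its $(0,2)$-part, which lies in $H^2(X,\cO_X)=H^1(B,\Omega_B^1)$. Reglue $X$ by the Hamiltonian flows of a cocycle representing the negative of this class. The result $X'$ is a degenerate twistor deformation of $X$ \cite{Markman,AR}, and it is K\"ahler \cite{SV}.

Outside codimension two, $X'$ is isomorphic to a fiber of $\operatorname{Pic}^{\pm d}\to A$. So $X'$ is bimeromorphic to the Albanese fiber $K_v$ of the moduli space of semistable sheaves on $A$ with Mukai vector $v=(0,H,\chi)$, for some $\chi\neq0$. In particular $X'$ is projective.

\subsubsection{Conclusion}
Suppose that $v$ is not primitive. Since $H$ is not of type $(2,2)$, the variety $K_v$ is then singular, locally factorial and terminal \cite{KLS,PR}. Such a variety is not birational to a hyperk\"ahler manifold \cite{Namikawa,GLR}. So $v$ is primitive, and $K_v$ is of generalized Kummer type \cite{Yoshioka}. Birational hyperk\"ahler manifolds are deformation equivalent \cite{Huy}. Hence $X'$, and therefore $X$, is of generalized Kummer type. \qed

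\begin{thebibliography}{FWWZ}

\bibitem[AR]{AR} A.~Abasheva and V.~Rogov. Shafarevich--Tate groups of holomorphic Lagrangian fibrations. arXiv:2112.10921.

\bibitem[Ba]{Bakker} B.~Bakker. A short proof of a conjecture of Matsushita. \emph{Adv. Math.} 482 (2025).

\bibitem[BLS]{BLS} C.~Birkenhake, H.~Lange and D.~van Straten. Abelian surfaces of type $(1,4)$. \emph{Math. Ann.} 285 (1989).

\bibitem[Bo]{Bottini} A.~Bottini. The tangent bundle of a generalized Kummer fourfold is obstructed. arXiv:2608.24860.

\bibitem[Br]{Bry} J.-L.~Brylinski. Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques. \emph{Ast\'erisque} 140--141 (1986).

\bibitem[EMa]{EMa} P.~Engel and L.~Marquand. Classification of hyperk\"ahler manifolds. In \emph{Report on the first Jane Street Math+AI Workshop}. arXiv:2612.50916.

\bibitem[EM]{EM} P.~Engel and M.~Mauri. Hyperk\"ahler SYZ conjecture. arXiv:2610.12277.

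\bibitem[FWWZ]{FWWZ} J.~Fu, B.~Wang, S.~Wang and Z.~Zheng. A sharp bound for the second Betti number of hyperk\"ahler sixfolds. arXiv:2610.15803.

\bibitem[FWZ]{FWZ} J.~Fu, S.~Wang and Z.~Zheng. The second Betti number of hyperk\"ahler manifolds in high dimensions. arXiv:2612.20935.

\bibitem[Fu]{Fujiki} A.~Fujiki. On primitively symplectic compact K\"ahler V-manifolds of dimension four. In \emph{Classification of algebraic and analytic manifolds}, Progr. Math. 39 (1983).

\bibitem[FL]{FL} W.~Fulton and R.~Lazarsfeld. Connectivity and its applications in algebraic geometry. In \emph{Algebraic geometry}, Lecture Notes in Math. 862 (1981).

\bibitem[GLR]{GLR} D.~Greb, C.~Lehn and S.~Rollenske. Lagrangian fibrations on hyperk\"ahler manifolds: on a question of Beauville. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).

\bibitem[GKLR]{GKLR} M.~Green, Y.-J.~Kim, R.~Laza and C.~Robles. The LLV decomposition of hyper-K\"ahler cohomology. arXiv:1906.03432.

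\bibitem[Gu]{Guan} D.~Guan. On the Betti numbers of irreducible compact hyperk\"ahler manifolds of complex dimension four. \emph{Math. Res. Lett.} 8 (2001).

\bibitem[HHZ]{HHZ} L.~H.~Halle, K.~Hulek and Z.~Zhang. Degenerations of generalized Kummer varieties. arXiv:2604.14890.

\bibitem[HS]{HS} N.~Hitchin and J.~Sawon. Curvature and characteristic numbers of hyper-K\"ahler manifolds. \emph{Duke Math. J.} 106 (2001).

\bibitem[Hu]{Huy} D.~Huybrechts. Compact hyperk\"ahler manifolds: basic results. \emph{Invent. Math.} 135 (1999).

\bibitem[HO]{HO} J.-M.~Hwang and K.~Oguiso. Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration. \emph{Amer. J. Math.} 131 (2009).

\bibitem[KLS]{KLS} D.~Kaledin, M.~Lehn and C.~Sorger. Singular symplectic moduli spaces. \emph{Invent. Math.} 164 (2006).

\bibitem[KV]{KV} L.~Kamenova and M.~Verbitsky. Lagrangian fibrations on hyperk\"ahler manifolds have no multiple fibers in codimension one. arXiv:2609.14804.

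\bibitem[KH]{KH} P.~Kennedy-Hunt. The logarithmic generalised Kummer locus and its tropicalisation. arXiv:2610.08935.

\bibitem[KL]{KL} Y.-J.~Kim and R.~Laza. A conjectural bound on the second Betti number for hyper-K\"ahler manifolds. arXiv:1909.06924.

\bibitem[KOS]{KOS} Y.-J.~Kim, K.~Oguiso and E.~Shinder. Obstructions for codimension one multiple fibers of Lagrangian and Calabi--Yau fibrations. arXiv:2608.10102.

\bibitem[Li]{Liu} Z.~Liu. Smoothness criterion for Fano orbifolds and bases of Lagrangian fibrations. arXiv:2610.20496.

\bibitem[LL]{LL} E.~Looijenga and V.~Lunts. A Lie algebra attached to a projective variety. \emph{Invent. Math.} 129 (1997).

\bibitem[Mar]{Markman} E.~Markman. Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type. In \emph{Algebraic and complex geometry}, Springer (2014).

\bibitem[Ma05]{Mat05} D.~Matsushita. Higher direct images of dualizing sheaves of Lagrangian fibrations. \emph{Amer. J. Math.} 127 (2005).

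\bibitem[Ma16]{MatDef} D.~Matsushita. On deformations of Lagrangian fibrations. In \emph{K3 surfaces and their moduli}, Progr. Math. 315 (2016).

\bibitem[Me]{Menet} G.~Menet. Global Torelli theorem for irreducible symplectic orbifolds. \emph{J. Math. Pures Appl.} 137 (2020).

\bibitem[Na]{Namikawa} Y.~Namikawa. On deformations of $\Q$-factorial symplectic varieties. \emph{J. Reine Angew. Math.} 599 (2006).

\bibitem[OAI]{OAI} OpenAI. \emph{The strong hyperk\"ahler SYZ conjecture} and \emph{Projective-space bases of Lagrangian fibrations}. Preprints (2026).

\bibitem[PR]{PR} A.~Perego and A.~Rapagnetta. Irreducible symplectic varieties from moduli spaces of sheaves on K3 and Abelian surfaces. \emph{Algebr. Geom.} 10 (2023).

\bibitem[Re]{Reider} I.~Reider. Vector bundles of rank 2 and linear systems on algebraic surfaces. \emph{Ann. of Math.} 127 (1988).

\bibitem[Sa]{Saito} M.~Saito. Mixed Hodge modules. \emph{Publ. RIMS} 26 (1990).

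\bibitem[SY]{SY} J.~Shen and Q.~Yin. Topology of Lagrangian fibrations and Hodge theory of hyper-K\"ahler manifolds. \emph{Duke Math. J.} 171 (2022).

\bibitem[SV]{SV} A.~Soldatenkov and M.~Verbitsky. Hermitian-symplectic and K\"ahler structures on degenerate twistor deformations. Preprint (2024).

\bibitem[Ve93]{VerHH} M.~Verbitsky. Hyperholomorphic bundles. arXiv:alg-geom/9307008.

\bibitem[Ve96]{Ver96} M.~Verbitsky. Cohomology of compact hyper-K\"ahler manifolds and its applications. \emph{Geom. Funct. Anal.} 6 (1996).

\bibitem[Vo]{Voisin} C.~Voisin. Footnotes to papers of O'Grady and Markman. arXiv:2106.06979.

\bibitem[Yo]{Yoshioka} K.~Yoshioka. Moduli spaces of stable sheaves on abelian surfaces. \emph{Math. Ann.} 321 (2001).

\end{thebibliography}
\end{document}
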